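\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\res}{\operatorname{res}}

\title[Principal groupoid models without twists]{Precompact subgroupoids and untwisted principal groupoid models for classifiable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

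\begin{document}

\begin{abstract}
We prove that every classifiable $\mathrm C^*$-algebra is the $\mathrm C^*$-algebra of a minimal, principal, amenable \'etale groupoid. In particular, the twist in X.~Li's groupoid models is never needed. The main step is to realise arbitrary torsion in $K_0$, together with an arbitrary unit class and pairing with traces. We do this by breaking orbits along finite orbits of precompact subgroupoids, whose rank functionals allow us to prescribe an extension of abelian groups.
\end{abstract}

\maketitle

\section{Introduction}

A $\mathrm C^*$-algebra is called \emph{classifiable} if it is separable, simple, nuclear, absorbs the Jiang--Su algebra $\cZ$, and satisfies the Universal Coefficient Theorem (UCT). Such algebras are determined by $K$-theory and traces \cite{Ph,GLN,EGLN,TWW,CETWW,CE,GL}. It is then natural to ask which of them come from dynamics. A general answer was given by X.~Li \cite{L20}: each has a Cartan subalgebra, and so by \cite{R08} it is the $\mathrm C^*$-algebra of a \emph{twisted} \'etale groupoid.

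In this article we ask whether the twist is necessary (see \cite{STW} for a discussion of groupoid models). Outside the classifiable class it can be, since a groupoid $\mathrm C^*$-algebra is isomorphic to its opposite algebra \cite{BS}. In the stably finite case, the twists of \cite{L20} are trivial when $K_0$ is torsion-free; they come from the line bundles that are used to produce torsion. Untwisted models for particular invariants were found by Putnam \cite{P18}, by Austin and Mitra \cite{AM}, and by Deeley, Putnam and Strung \cite{DPS18,DPS24}. The models of \cite{DPS24} do allow torsion in $K_0$, but as a direct summand and with restrictions on the rest of the invariant. To our knowledge the general stably finite case has remained open. Purely infinite classifiable algebras have untwisted models with isotropy \cite{Sp,Ka,CFH}. Principal models were obtained for some of them in \cite{BCSS}, and by Evington and Sibbel \cite{ES} for the stable ones and those whose unit has infinite order in $K_0$.

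One step of our proof uses a result of B\"onicke and K.~Li \cite{BL}, which builds on \cite{GWY}. They approximate a twisted groupoid by precompact open subgroupoids. The $\mathrm C^*$-algebras of these are subhomogeneous, and their irreducible representations can be read off from the finite orbits. In \cite{BL} this bounds the nuclear dimension. We use the same representations to \emph{change} $K$-theory.

The strategy is as follows. Write the desired $K_0$-group as an extension
$$0\to N\to M_0\to P\to 0,$$
where $N$ consists of the elements that vanish on all traces. The group $P$ is torsion-free, so it has an untwisted model $G$. Without changing the invariant, we insert into $G$ a groupoid with $K_0$-group $N$, on an invariant set of measure zero. We then cut each orbit in this set into two dense parts, which adds $N$ to $K_0$. One part is assembled from finite orbits of larger and larger precompact subgroupoids. The rank functionals of these orbits can be combined to give any prescribed extension class, and one further piece adjusts the class of the unit. Orbit breaking goes back to Putnam \cite{P89} and is also the tool of \cite{DPS18,DPS24}; what is new here is the control of the extension. This gives our main result (see Theorem~\ref{thm:range}):

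\begin{thmx}\label{A}
Let $T$ be a non-empty metrisable Choquet simplex, let $M_0,M_1$ be countable abelian groups, and let $\rho\colon M_0\to\Aff(T)$ be a homomorphism. Assume that either
\begin{enumerate}
\item[(a)] an element $u\in M_0$ with $\rho(u)=1$ is given, or
\item[(b)] $\rho(M_0)$ contains no strictly positive function.
\end{enumerate}
Then there is a minimal, principal, amenable, second-countable, locally compact Hausdorff \'etale groupoid $H$ such that $K_i(C^*(H))\cong M_i$, the cone of densely finite lower semicontinuous traces on $C^*(H)$ is $\mathbb R_+T$, and the pairing of $K_0$ with traces is $\rho$. In case \textup{(a)}, $C^*(H)$ is unital, $T$ is its tracial state space, and $[1]=u$.
\end{thmx}

Together with classification, and a short separate argument in the purely infinite case, this answers the question completely (see Theorems~\ref{thm:sf} and~\ref{thm:pi}):

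\begin{thmx}\label{B}
Every classifiable $\mathrm C^*$-algebra, unital or not, is isomorphic to $C^*(G)$ for a minimal, principal, amenable, second-countable, locally compact Hausdorff \'etale groupoid $G$.
\end{thmx}

Nuclear $\mathrm C^*$-algebras with a Cartan subalgebra satisfy the UCT \cite{BaL17}. Hence we can sharpen the characterisation of the UCT that follows from \cite{L20}:

\begin{corx}\label{C}
For a separable, simple, nuclear, $\cZ$-stable $\mathrm C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ satisfies the UCT;
\item $A$ has a $\mathrm C^*$-diagonal in the sense of \cite{Ku};
\item $A$ is the reduced $\mathrm C^*$-algebra of a principal second-countable locally compact Hausdorff \'etale groupoid.
\end{enumerate}
\end{corx}

Section~\ref{sec:orbits} extracts rank functionals from precompact subgroupoids. Section~\ref{sec:range} contains the construction and the proof of Theorem~\ref{A}. In Section~\ref{sec:app} we deduce Theorem~\ref{B} and give examples.

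\section{Finite orbits of precompact subgroupoids}\label{sec:orbits}

\textbf{From now on all groupoids are second-countable, locally compact, Hausdorff, \'etale and amenable.} For \'etale groupoids, amenability is equivalent to nuclearity of the reduced $\mathrm C^*$-algebra, and it is preserved by all constructions below. We write $G^0$ for the unit space, $s,r$ for source and range, $G|_Y$ for the reduction to $Y\subseteq G^0$, and $K_*(G)$ for $K_*(C^*(G))$. The full equivalence relation on a countable discrete set $I$ is denoted $R_I$. A subset of $G^0$ is \emph{full} if it meets every orbit. For $C\subseteq G$, it is \emph{$C$-invariant} if no element of $C$ has exactly one of its source and range in it. A \emph{model} is a minimal principal groupoid.

We use the following standard facts freely.
\begin{itemize}
\item Open subgroupoids give subalgebras, increasing unions give inductive limits, and closed invariant sets give exact sequences.
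\item If $U\subseteq G^0$ is open and full, then $K_*(G|_U)\to K_*(G)$ is an isomorphism, and every invariant Radon measure on $U$ extends to one on $G^0$.
\item $C^*(G)$ satisfies the UCT \cite{Tu}. If $G$ is a model, then $C^*(G)$ is simple, $C_0(G^0)$ is a $\mathrm C^*$-diagonal, and the densely finite lower semicontinuous traces correspond to the invariant Radon measures on $G^0$.
\item If $G^0$ is compact and has a unique invariant probability measure $\mu$, then the invariant Radon measures for $G'\times G$ are the products $\nu\times\mu$ with $\nu$ invariant for $G'$.
\end{itemize}

\subsection{Inductive limits}
A \emph{covering} $\pi\colon V'\to V$ is a continuous, proper, surjective homomorphism which maps each source fibre bijectively onto a source fibre. Thus $V'\cong V\times_{V^0}V'^0$, and $f\mapsto f\circ\pi$ embeds $C^*(V)$ into $C^*(V')$. We write $V\rightsquigarrow V''$ for an open subgroupoid $V'\subseteq V''$ together with a covering $V'\to V$. It is \emph{unital} if $V'$ contains all units of $V''$ and the unit spaces are compact.

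A sequence $V_1\rightsquigarrow V_2\rightsquigarrow\cdots$ of principal groupoids has a \emph{limit} $V$; see \cite[Section~3]{BaL20} and \cite[Section~5]{L20}. This is a principal groupoid which is an increasing union of open subgroupoids $V_m^\infty$ with compatible coverings $\pi_m\colon V_m^\infty\to V_m$, and $C^*(V)=\varinjlim C^*(V_m)$. In the unital case $V^0=\varprojlim V_m^0$, and the elements of $V_m^\infty$ are obtained by successively lifting elements of $V_m$.

We need the torsion-free case of X.~Li's theorem, including the form of the building blocks. A one-dimensional NCCW complex is an algebra
$$\{(a,f)\in F\oplus C([0,1],F')\mid f(0)=\gamma_0(a),\ f(1)=\gamma_1(a)\},$$
where $\gamma_0,\gamma_1\colon F\to F'$ are $*$-homomorphisms of finite-dimensional $\mathrm C^*$-algebras.

\begin{thm}[{\cite[Theorems~1.2 and~1.3, Corollary~1.8, and their proofs]{L20}}]\label{thm:Li}
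Let $T$ be a non-empty metrisable Choquet simplex. Let $P\subseteq\Aff(T)$ be a countable subgroup which either contains $1$ or contains no strictly positive function. Then there is a model $G$ with $K_0(G)=P$ and $K_1(G)=0$ whose tracial states form the simplex $T$, whose densely finite traces are all bounded, and whose pairing is evaluation. It is the limit of principal groupoids $B_m$ such that each $C^*(B_m)$ is a one-dimensional NCCW complex. If $1\in P$, the system is unital and $[1]=1$.
\end{thm}

For $P=\ZZ$ and $T$ a point we get a model $J$ with $C^*(J)\cong\cZ$. We put $X=J^0$ and let $\mu$ be its invariant probability measure. All orbits of $J$ are infinite, so $X$ has no isolated points and $\mu$ has no atoms.

\subsection{Rank functionals}
A finite orbit $\omega$ of a principal groupoid $V$ gives a representation of $C^*(V)$ on $\ell^2(\omega)$, and hence a homomorphism $\rk_\omega\colon K_0(V)\to\ZZ$. Precompact subgroupoids have only finite orbits. The next result says that there are enough rank functionals, even if we only look inside one orbit of $G$.

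\begin{prop}\label{prop:ranks}
Let $G$ be as in Theorem~\ref{thm:Li} and let $O$ be an orbit of $G$. There are non-empty precompact open subgroupoids $G_1\subseteq G_2\subseteq\cdots$ with union $G$, finitely generated free abelian groups $\Lambda_m$, and homomorphisms $\varphi_m\colon\Lambda_m\to\Lambda_{m+1}$ and $\lambda_m\colon\Lambda_m\to K_0(G_m)$ such that:
\begin{enumerate}
\item $\lambda_{m+1}\varphi_m=\lambda_m$ in $K_0(G_{m+1})$, and the induced map $\varinjlim\Lambda_m\to K_0(G)$ is an isomorphism;
\item the functionals $\rk_\omega\circ\lambda_m$, for $G_m$-orbits $\omega\subseteq O$, generate $\Hom(\Lambda_m,\ZZ)$;
\item if $1\in P$, then $G_m^0=G^0$ and $\lambda_m(u_m)=[1]$ for some $u_m\in\Lambda_m$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Lambda_m=K_0(B_m)$, with the connecting maps $\varphi_m$. In the notation above, $\Lambda_m$ is the kernel of $(\gamma_0)_*-(\gamma_1)_*\colon K_0(F)\to K_0(F')$, so it is a direct summand of $K_0(F)$. Hence $\Hom(\Lambda_m,\ZZ)$ is generated by the ranks of irreducible representations of $C^*(B_m)$. This algebra is subhomogeneous and $B_m$ is principal. By \cite[Proposition~2.5]{BL} and its proof, the orbits of $B_m$ have bounded size and every irreducible representation is the one on $\ell^2(\omega)$ for an orbit $\omega$. So the rank functionals of $B_m$-orbits generate $\Hom(\Lambda_m,\ZZ)$.

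Since orbits have bounded size and $B_m$ is principal, every precompact open subset of $B_m$ generates a precompact open subgroupoid. By continuity of $K_0$, a sufficiently large such subgroupoid $Q_m$ admits a right inverse $\lambda_m'\colon\Lambda_m\to K_0(Q_m)$ of the natural map. Let $G_m=\pi_m^{-1}(Q_m)$, which is precompact as $\pi_m$ is proper, and let $\lambda_m$ be $\lambda'_m$ followed by pullback. Choose the $Q_m$ inductively so large that the $G_m$ increase and exhaust $G$. Two homomorphisms from a finitely generated group to $K_0(Q_m)$ which agree in $K_0(B_m)$ already agree after enlarging $Q_m$. So we can also arrange (1) and (3).

For (2), let $\omega=\{x_1,\dots,x_n\}$ be a $B_m$-orbit. Choose open bisections $\beta_1,\dots,\beta_n$ with common source $U\ni x_1$ and disjoint ranges such that $\beta_ix_1=x_i$. For $x\in U$ put $\omega_x=\{\beta_1x,\dots,\beta_nx\}$. We claim that $\omega_x$ is $Q_m$-invariant for $x$ close to $x_1$. Otherwise there are $y_k\to x_1$ and $g_k\in Q_m$ with $s(g_k)\in\omega_{y_k}$ and $r(g_k)\notin\omega_{y_k}$. By precompactness we may assume that $g_k\to g\in B_m$. Then $s(g),r(g)\in\omega$, so $g$ lies in some $\beta_j\beta_i^{-1}$ by principality. This set is open, so it contains $g_k$ for large $k$, a contradiction.

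After shrinking $U$, the representations of $C^*(Q_m)$ on $\ell^2(\omega_x)\cong\mathbb C^n$ thus depend continuously on $x\in U$. Shrinking $U$ again, they all induce $\rk_\omega$ on $\Lambda_m$ via $\lambda'_m$. As $O$ is dense, it meets $\pi_m^{-1}(U)$ in some point $o$. Lift $\omega_{\pi_m(o)}$ to the $B_m^\infty$-orbit of $o$. The lift is a $G_m$-invariant subset of $O$, and its intersection with $G_m^0$ is a finite union of $G_m$-orbits. Their rank functionals add up to $\rk_\omega$ on $\Lambda_m$.
\end{proof}

\begin{cor}\label{cor:coprime}
Let $O$ be an orbit of $J$ and let $C\subseteq J^n$ be compact. Then there are finite $C$-invariant subsets of $O^n$ whose cardinalities have greatest common divisor $1$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:ranks} to $J$ and take $m$ with $C\subseteq(J_m)^n$. The map $\Lambda_m\to K_0(J)=\ZZ$ sends $u_m$ to $1$, and $\rk_\omega(\lambda_m(u_m))=|\omega|$. So the sizes of the $J_m$-orbits in $O$ have greatest common divisor $1$. The same then holds for their $n$-fold products.
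\end{proof}

\section{Principal groupoids with prescribed $K$-theory and traces}\label{sec:range}

\subsection{Removing isotropy}
By \cite{DPS18} there is a minimal homeomorphism $\zeta$ of an infinite, compact, connected metric space $\Omega$ such that $\mathbb C\subseteq C(\Omega)$ induces an isomorphism in $K$-theory. All non-zero powers of $\zeta$ are minimal, since $\Omega$ is connected. Given a continuous homomorphism $c\colon G\to\ZZ$, let $G$ act on $G^0\times\Omega$ by $g\cdot(s(g),z)=(r(g),\zeta^{c(g)}z)$, and let $G^\zeta$ be the transformation groupoid. Point-like systems are used for a similar purpose in \cite{ES}.

\begin{lemma}\label{lem:skew}
Suppose that $G$ is minimal but not principal, and that $c$ is injective on every isotropy group. Then $G^\zeta$ is a model, and the covering $G^\zeta\to G$ induces an isomorphism $K_*(G)\cong K_*(G^\zeta)$.
\end{lemma}

\begin{proof}
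Principality holds because $\zeta$ has no periodic points. Let $Y\subseteq G^0\times\Omega$ be closed, invariant and non-empty. Its projection is closed and invariant, so all fibres $Y_x\subseteq\Omega$ are non-empty. If $x$ has non-trivial isotropy, then $Y_x$ is invariant under a non-zero power of $\zeta$, so $Y_x=\Omega$. The set $\{x\mid Y_x=\Omega\}$ is closed and invariant, hence equal to $G^0$. Thus $G^\zeta$ is minimal.

The inclusion $C^*(G)\subseteq C^*(G^\zeta)$ is equivariant for the circle actions defined by $c$. On the skew product $G\times_c\ZZ$ the cocycle $c$ is a coboundary. Therefore the induced map of crossed products by $\mathbb T$ can be identified with
$$C^*(G\times_c\ZZ)\to C^*(G\times_c\ZZ)\otimes C(\Omega),\qquad a\mapsto a\otimes1.$$
This is an isomorphism in $K$-theory by the K\"unneth theorem. The Pimsner--Voiculescu sequences of the dual actions and Takai duality finish the proof.
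\end{proof}

\begin{prop}\label{prop:L}
For all countable abelian groups $N_0,N_1$ there is a principal groupoid $L$ with compact unit space and $K_i(L)\cong N_i$ such that $L$ has no invariant probability measure, and every element of $K_0(L)$ is the class of a full compact open subset of $L^0$.
\end{prop}

\begin{proof}
Let $(A_0,A_1)$ be countable abelian groups with $A_1$ free. By \cite{Sz}, they are the $K$-groups of the $\mathrm C^*$-algebra of an infinite, row-finite, strongly connected graph. Reduce the graph groupoid to the cylinder set $D$ of a vertex $v$. There are two return paths at $v$, neither of which extends the other. Their cylinder sets are disjoint copies of $D$ inside $D$. This excludes invariant probability measures. It also shows that sums of classes of compact open subsets of $D$ are again such classes, and that $-[D]$ is one. Every vertex cylinder has a copy in $D$, and the vertex classes generate $K_0$. Taking complements in $D$, we see that every element of $K_0$ is the class of a non-empty compact open subset of $D$.

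Lemma~\ref{lem:skew}, applied to the length cocycle, now gives a model $L(A_0,A_1)$ with the same $K$-groups and the same two properties. Put
$$L=L(N_0,0)\sqcup\bigl(L(N_1,0)\times L(0,\ZZ)\bigr).$$
By the K\"unneth theorem the second summand has $K$-groups $(0,N_1)$. Adding its whole unit space to a non-empty compact open subset of the first gives a full set with the same class.
\end{proof}

\subsection{Inserting a groupoid on a null set}
Fix $L$ as in Proposition~\ref{prop:L}. We first approximate the cone over $L$ by finite orbits. This is a groupoid version of Voiculescu's proof that cones are quasidiagonal \cite{V}.

Choose compact symmetric sets $C_1\subseteq C_2\subseteq\cdots$ whose interiors cover $L$. Choose $p_k\in L^0$ such that every non-empty open set contains $p_k$ for infinitely many $k$. Let $d_k(p)\in\{0,1,\dots,\infty\}$ be the least number of elements of $C_k$ needed to pass from $p_k$ to $p$, and put
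$$t_k(p)=\max\{0,1-d_k(p)/k\},\qquad F_k=\{p\mid t_k(p)>0\}.$$
Then $F_k$ is a finite subset of one orbit, and
\begin{equation}\label{eq:slow}
|t_k(r(g))-t_k(s(g))|\le1/k\qquad(g\in C_k).
\end{equation}
Put $t_\infty=1$ and $F_\infty=L^0$, and let
$$E=\bigsqcup_{k\in\NN\cup\{\infty\}}\{k\}\times(0,1]\times L|_{F_k},$$
with the groupoid operations in the last coordinate. Call $a\,t_k(s(g))$ the \emph{height} of $(k,a,g)$. We topologise $E$ by the injection
$$(k,a,g)\mapsto\bigl(k,\ a\,t_k(s(g)),\ g\bigr)\in(\NN\cup\{\infty\})\times(0,1]\times L.$$
For $\theta\in(0,1]$ put $\theta\cdot(k,a,g)=(k,\theta a,g)$. Let $\widehat E=E\cup\{\star\}$ be obtained by adding a unit $\star$ which compactifies $E^0$. We set $0\cdot e=\theta\cdot\star=\star$.

\begin{lemma}\label{lem:cone}
$\widehat E$ is a principal groupoid with $K_0(\widehat E)=\ZZ[1]$ and $K_1(\widehat E)=0$. The units with $k<\infty$ form a dense open subset of $\widehat E^0$, and scaling is a continuous map $[0,1]\times\widehat E^0\to\widehat E^0$.
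\end{lemma}

\begin{proof}
The injection has closed image, so $E$ is locally compact and Hausdorff. The part with $k<\infty$ is open and has the product topology. The height of a product is that of its second factor, so multiplication is continuous. Inversion is continuous by \eqref{eq:slow}.

To see that $E$ is \'etale at $(\infty,a,g)$, take an open bisection $\beta\ni g$ and $k_0>2/a$ with $\beta\subseteq C_{k_0}$. Consider the elements with $k\ge k_0$, height greater than $a/2$, and last coordinate in $\beta$. By \eqref{eq:slow}, the source map sends them homeomorphically onto the units with $k\ge k_0$, height greater than $a/2$, and last coordinate in $s(\beta)$. The reductions to $k<\infty$ and $k=\infty$ are amenable and principal, so $E$ is too.

The unit $(\infty,a,p)$ is a limit of units $(k,a,p_k)$, and a sequence of units tends to $\star$ exactly when its heights tend to $0$. This gives the last sentence of the lemma. Finally, for $\theta>0$ scaling is an isomorphism of $E$ onto its reduction to a closed invariant set. So $f\mapsto f(\theta\,\cdot\,)$ is a point-norm continuous path of endomorphisms of $C^*(E)$. A given $f\in C_c(E)$ is sent to $0$ for small $\theta$. Thus $C^*(E)$ is contractible, and $C^*(\widehat E)$ is its unitisation.
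\end{proof}

We say that a continuous injective homomorphism $\iota\colon\cL\to W$ is an \emph{immersion} if it maps each source fibre onto a source fibre. Then $\iota(\cL^0)$ is invariant, and we regard $\cL^0$ as a subset of $W^0$ with a finer topology. If $Y\subseteq\cL^0$ is compact and open, then $Y$ is closed in $W^0$, and $\iota$ is a homeomorphism between the two spaces of arrows with source in $Y$. Indeed, it is a continuous bijection between spaces that are \'etale over $Y$.

The connecting maps in the next proof are modelled on those of Jiang and Su \cite{JS}.

\begin{prop}\label{prop:W}
There are a model $W$ with compact unit space, a countably infinite set $I$, and an immersion of $\cL=R_I\times L$ into $W$, such that:
\begin{enumerate}
\item $K_0(W)=\ZZ[1]$, $K_1(W)=0$, and $W$ has a unique invariant probability measure;
\item for all compact sets $C\subseteq W$ and $C'\subseteq\cL^0$ and every $y\in K_0(\cL)$, there is a full compact open set $Y\subseteq\cL^0\setminus C'$ which is $C$-invariant and has class $y$.
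\end{enumerate}
\end{prop}

\begin{proof}
Fix $x_*\in X$ with orbit $O_*$, and a sequence $(k_n)$ in which every natural number occurs infinitely often. For each $n\ge1$ choose:
\begin{itemize}
\item an open set $U_n\ni x_*$ with $\mu(U_n)\le1/2$, and $h_n\in C_c(U_n,[0,1])$ with $h_n(x_*)=1$;
\item open bisections $\beta_p\subseteq J$, for $p\in F_{k_n}$, with common source $U_n'$, whose ranges are pairwise disjoint and disjoint from $U_n$;
\item a function $h_n'\in C_c(U_n',[0,1])$ taking all the values $j/n$, $1\le j\le n$;
\item a point $x_n'\in O_*$ outside $U_n$ and outside the ranges of the $\beta_p$.
\end{itemize}
This is possible since $O_*$ is infinite, $\mu$ has no atoms and $X$ has no isolated points. Define $\psi_n\colon X\times\widehat E^0\to\widehat E^0$ by
$$\psi_n(x,e)=\begin{cases}h_n(x)\cdot e&\text{if }x\in U_n,\\
(k_n,h_n'(b),p)&\text{if }x=\beta_pb\text{ and }h'_n(b)>0,\\
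\star&\text{otherwise.}\end{cases}$$
It is continuous by Lemma~\ref{lem:cone}, and $\psi_n(x_*,e)=e$.

Consider the open subgroupoid of $J\times\widehat E$ consisting of all units, the pairs $(x,g)$ with $h_n(x)>0$ and $g\in E$, and the pairs $(\gamma,e)$ with $e\in\widehat E^0$ where $\gamma$ is the arrow from $\beta_qb$ to $\beta_pb$ and $h_n'(b)>0$. Send $(x,g)$ to $h_n(x)\cdot g$, and send $(\gamma,e)$ to the arrow from $(k_n,h_n'(b),q)$ to $(k_n,h_n'(b),p)$. This extends $\psi_n$ to a covering, so we have a unital $\widehat E\rightsquigarrow J\times\widehat E$. Multiplying by $J^{n-1}$ gives $V_{n-1}\rightsquigarrow V_n$, where $V_n=J^n\times\widehat E$. Let $W$ be the limit. Each $V_n$ has $K$-groups $(\ZZ[1],0)$, and hence so does $W$.

\emph{Minimality.} A non-empty open subset of $W^0$ contains the preimage of some non-empty open $U\times U'\subseteq X^m\times\widehat E^0$. By Lemma~\ref{lem:cone} and the choice of $(k_n)$ and $h_n'$, there are $n>m$, $b\in U_n'$ and $p\in F_{k_n}$ with $(k_n,h_n'(b),p)\in U'$. For $x\in U$, the bonding maps send all of $\{(x,x_*,\dots,x_*,\beta_pb)\}\times\widehat E^0$ into $U\times U'$. By compactness they do so for $U''\times\widehat E^0$, where $U''\subseteq X^n$ is a non-empty open set. Every $V_n$-orbit meets $U''\times\widehat E^0$, because $J^n$ is minimal. So $W$ is minimal.

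\emph{Measures.} Each $C^*(V_n)$ has a tracial state, so $W$ has an invariant probability measure. Its image on $V_n^0$ has the form $\mu^n\times\nu_n$, and $\nu_{n-1}=(\psi_n)_*(\mu\times\nu_n)$. Outside $U_n$ the map $\psi_n$ does not depend on $e$. Two such sequences therefore satisfy $\|\nu_{n-1}-\nu_{n-1}'\|\le\frac12\|\nu_n-\nu_n'\|$ for all $n$, so they coincide. This proves (1).

\emph{The immersion.} Let $I$ be the set of sequences in $O_*$ that are eventually equal to $x_*$. Send $(x,p)\in I\times L^0$ to the point of $W^0$ whose coordinate in $V_n^0$ is $(x_1,\dots,x_n,(\infty,1,p))$ for all large $n$. The covering is the identity on $\widehat E$ over $x_*$. Hence arrows of $J^n\times(\{\infty\}\times\{1\}\times L)$ lift to $W$ without changing the later coordinates $x_*$, and every arrow of $W$ starting at one of our points arises in this way. This defines an immersion of $R_I\times L$.

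For (2), choose $n$ with $C\subseteq V_n^\infty$. Corollary~\ref{cor:coprime} gives finite sets $\omega_1,\dots,\omega_l\subseteq O_*^n$, invariant under the image of $C$ in $J^n$, and integers $a_i$ with $\sum_ia_i|\omega_i|=1$. Let $D_i\subseteq L^0$ be a full compact open set of class $a_iy$. Choose distinct tails $\xi_i=(x_{n+2},x_{n+3},\dots)$, eventually equal to $x_*$, such that
$$Y=\bigsqcup_i\omega_i\times\{x_{n+1}'\}\times\{\xi_i\}\times D_i\subseteq I\times L^0$$
misses $C'$. Then $Y$ is full and has class $y$. Since $\psi_{n+1}(x'_{n+1},\cdot)=\star$, the points of $Y$ lie over $X^n\times\{\star\}\subseteq V_n^0$. Arrows of $V_n^\infty$ at these points change only the first $n$ coordinates. So $Y$ is $C$-invariant.
\end{proof}

\subsection{Breaking orbits}
We can now put the pieces together.

\begin{thm}\label{thm:range}
Let $(T,M_0,M_1,\rho)$, and $u$ in case \textup{(a)}, be as in Theorem~\ref{A}. Put $P=\rho(M_0)$ and $N=\ker\rho$. Let $G$ be given by Theorem~\ref{thm:Li}, and let $W$ be given by Proposition~\ref{prop:W} for a groupoid $L$ with $K$-groups $(N,M_1)$. Then $\Gamma=G\times W$ has an open subgroupoid $H$ such that:
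\begin{enumerate}
\item $H^0=\Gamma^0$ and $H$ is a model;
\item $H$ and $\Gamma$ have the same invariant Radon measures;
\item $K_1(H)\cong M_1$, and $K_0(H)\cong M_0$ by an isomorphism which identifies the map $K_0(H)\to K_0(\Gamma)=P$ with $\rho$, and in case \textup{(a)} identifies $[1]$ with $u$.
\end{enumerate}
\end{thm}

By Proposition~\ref{prop:W}(1) and the K\"unneth theorem, $\Gamma$ has the same $K$-theory, traces and pairing as $G$. So this statement implies Theorem~\ref{A}.

\begin{proof}
Fix an orbit $O$ of $G$ and the data of Proposition~\ref{prop:ranks}. Then $\cL'=R_O\times\cL$ is immersed in $\Gamma$, and $K_*(\cL')=K_*(L)$. Since $\Lambda_m$ is free, the map $\Lambda_m\to K_0(G)=P$ lifts to a homomorphism $\eta_m\colon\Lambda_m\to M_0$. Put
\begin{equation}\label{eq:f}
f_m=\eta_m-\eta_{m+1}\varphi_m\in\Hom(\Lambda_m,N).
\end{equation}
Let $(U_m)$ be a sequence of non-empty open subsets of $G^0$ in which each member of a countable base occurs infinitely often.

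\smallskip
\emph{Step 1: the cut.} Let $Z_0=\{o\}\times Y$, where $o\in O\cap G_1^0$ and $Y\subseteq\cL^0$ is full, compact and open. We give $Y$ the class $u-\eta_1(u_1)\in N$ in case (a), and the class $0$ in case (b).

Now let $m\ge1$. Let $C_m'\subseteq\cL^0$ be a compact set containing all subsets of $\cL^0$ chosen so far, and the $m$-th member of a fixed compact exhaustion. No $W$-orbit lies in $C_m'$, since $I$ is infinite. By compactness there is a precompact open set containing $W^0$ which generates a subgroupoid $W_m\subseteq W$ none of whose orbits lies in $C_m'$. We take the $W_m$ to be increasing with union $W$.

As $\Hom(\Lambda_m,N)=\Hom(\Lambda_m,\ZZ)\otimes N$, Proposition~\ref{prop:ranks}(2) lets us write
\begin{equation}\label{eq:rk}
f_m=\sum_{i=0}^l(\rk_{\omega_i}\circ\lambda_m)\,y_i
\end{equation}
with $G_m$-orbits $\omega_i\subseteq O$ and $y_i\in N$. By adding a term with $y_0=0$, we may assume that $\omega_0$ meets $U_m$ whenever $G_m^0$ does. Proposition~\ref{prop:W}(2) gives pairwise disjoint, full, compact open, $W_m$-invariant sets $Y_0,\dots,Y_l,Y'\subseteq\cL^0\setminus C_m'$ with $[1_{Y_i}]=y_i$. Put
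$$Z_m=\bigsqcup_{i=0}^l\omega_i\times Y_i,\qquad Z_m'=\omega_0\times Y'.$$

The sets $Z_m$ and $Z_m'$ are pairwise disjoint, full, compact and open in $\cL'^0$, and form a locally finite family there. So $S=\bigcup_{m\ge0}Z_m$ and its complement are full open subsets of $\cL'^0$. Define
$$H=\{g\in\Gamma\mid s(g)\in S\iff r(g)\in S\}.$$
This is a subgroupoid containing $\Gamma^0$. Put $\Gamma_m=G_m\times W_m$, $H_m=H\cap\Gamma_m$ and $S_m=Z_0\cup\dots\cup Z_{m-1}\subseteq\Gamma_m^0$. For $n\ge m$ the set $Z_n$ is $\Gamma_m$-invariant, and hence
$$H_m=\{g\in\Gamma_m\mid s(g)\in S_m\iff r(g)\in S_m\}.$$
The set $S_m$ is compact and open in $\cL'^0$. By the remark on immersions, the arrows of $\Gamma$ with source in $S_m$ and range outside $S_m$ form a closed set. Thus $H_m$ is open, and so is $H=\bigcup_mH_m$. In particular, $H$ is an amenable principal \'etale groupoid.

\smallskip
\emph{Step 2: minimality.} The groupoid $\Gamma$ is minimal, and its orbits outside $\cL'^0$ are also $H$-orbits. A $\Gamma$-orbit $\mathcal O\subseteq\cL'^0$ splits into the two $H$-orbits $\mathcal O\cap S$ and $\mathcal O\setminus S$. Let $U\subseteq G^0$ be a basic open set and let $U'\subseteq W^0$ be non-empty and open. Choose $m$ with $U_m=U$, so large that $G_m^0$ meets $U$ and every $W_m$-orbit meets $U'$. The latter is possible since $W$ is minimal and $W^0$ is compact. By fullness, $\mathcal O$ contains points of $\omega_0\times Y_0\subseteq S$ and of $Z_m'\subseteq\cL'^0\setminus S$, where $\omega_0$ and $Y_0$ are those of stage $m$. Their $\Gamma_m$-orbits stay in these sets and meet $U\times U'$. This proves (1).

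\smallskip
\emph{Step 3: measures.} Let $\nu$ be an $H$-invariant Radon measure. Its restriction to $S$ is a Radon measure for the topology of $\cL'^0$, and it is invariant under $\cL'|_S$. It extends to an invariant Radon measure on $\cL'^0$. This measure vanishes, since $L$ has no invariant probability measure. The same argument applies to $\cL'^0\setminus S$. So $\nu(\cL'^0)=0$. As $H$ and $\Gamma$ agree outside $\cL'^0$, the measure $\nu$ is $\Gamma$-invariant. The converse is clear, which proves (2).

\smallskip
\emph{Step 4: an exact sequence.} The set $S_m$ is closed and $H_m$-invariant, so there is an exact sequence
$$0\to C^*(\Gamma_m|_{\Gamma_m^0\setminus S_m})\to C^*(H_m)\to C^*(\Gamma_m|_{S_m})\to0.$$
By the choice of $W_m$, the open set $\Gamma_m^0\setminus S_m$ is full for $\Gamma_m$. Hence the inclusion of the ideal into $C^*(\Gamma_m)$ is an isomorphism in $K$-theory. This inclusion factors through $C^*(H_m)$, so the boundary maps vanish and
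\begin{equation}\label{eq:split}
(i_m,\res_m)\colon K_*(H_m)\xrightarrow{\ \cong\ }K_*(\Gamma_m)\oplus K_*(\Gamma_m|_{S_m}).
\end{equation}
Here $i_m$ is induced by inclusion and $\res_m$ by the quotient map.

No arrow of $H_m$ joins $S_m$ to $Z_m$. So on $C^*(H_m)$, restriction to $S_{m+1}$ is the direct sum of the restrictions to $S_m$ and to $Z_m$. Omitting maps induced by inclusions, we get
\begin{equation}\label{eq:tri}
\res_{m+1}(x)=\res_m(x)+\theta_m(i_m(x))\qquad(x\in K_*(H_m)),
\end{equation}
where $\theta_m\colon K_*(\Gamma_m)\to K_*(\Gamma_{m+1}|_{S_{m+1}})$ is induced by restriction to the closed $\Gamma_m$-invariant set $Z_m$.

By \eqref{eq:split} and \eqref{eq:tri}, the direct system $(\ker i_m)$ is isomorphic to the system $K_*(\Gamma_m|_{S_m})$ with the maps induced by inclusion. The groupoids $\Gamma_m|_{S_m}$ are open subgroupoids of $\cL'|_S$ and exhaust it, and $S$ is full. So the limit of this system is $K_*(\cL')=K_*(L)$, and we obtain
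\begin{equation}\label{eq:ext}
0\to K_*(L)\xrightarrow{\ j\ }K_*(H)\to K_*(\Gamma)\to0.
\end{equation}
Since $K_1(\Gamma)=0$, it follows that $K_1(H)\cong M_1$.

\smallskip
\emph{Step 5: the extension class and the unit.} For $x\in\Lambda_m$ put $\tilde x=\lambda_m(x)\otimes[1_{W^0}]\in K_0(\Gamma_m)$. Let $\sigma_m(x)\in K_0(H)$ be the image of the class corresponding to $(\tilde x,0)$ under \eqref{eq:split}. For $b\in C^*(G_m)$, the restriction of $b\otimes1$ to $\omega_i\times Y_i$ is the operator defined by $b$ on $\ell^2(\omega_i)$, tensored with $1_{Y_i}$. By \eqref{eq:rk}, the image of $\theta_m(\tilde x)$ in $K_0(L)=N$ is therefore $f_m(x)$. Now \eqref{eq:tri} and Proposition~\ref{prop:ranks}(1) give
\begin{equation}\label{eq:sigma}
\sigma_m=\sigma_{m+1}\varphi_m+jf_m.
\end{equation}

Let $M$ be the direct limit of the groups $\Lambda_m\oplus N$ under the maps
$$(x,y)\mapsto(\varphi_m(x),\,y+f_m(x)).$$
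It is an extension of $P$ by $N$. By \eqref{eq:f} and \eqref{eq:sigma}, the formulas
$$(x,y)\mapsto\eta_m(x)+y\qquad\text{and}\qquad(x,y)\mapsto\sigma_m(x)+j(y)$$
define homomorphisms $M\to M_0$ and $M\to K_0(H)$. Both are maps of extensions of $P$ by $N$, the second by \eqref{eq:ext}. By the five lemma both are isomorphisms.

Finally, in case (a), \eqref{eq:split} sends $[1]\in K_0(H_1)$ to $([1],[1_{Z_0}])$. Hence
$$[1]=\sigma_1(u_1)+j\bigl(u-\eta_1(u_1)\bigr)\in K_0(H),$$
and this element corresponds to $u\in M_0$. This proves (3).
\end{proof}

\section{Applications to classifiable $\mathrm C^*$-algebras}\label{sec:app}

A classifiable algebra is either purely infinite or has a non-zero densely finite lower semicontinuous trace. In the second case we use the classification theorem \cite{GLN,EGLN,TWW,CETWW,CE,GL} in the following form. Unital algebras are determined by $K_0$, $[1]$, $K_1$, the tracial state space and the pairing. Stable algebras are determined by $K_0$, $K_1$, the cone of traces and the pairing. This cone always has a base which is a metrisable Choquet simplex.

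\begin{thm}\label{thm:sf}
Every stably finite classifiable $\mathrm C^*$-algebra $A$ is the $\mathrm C^*$-algebra of a model.
\end{thm}

\begin{proof}
If $A$ is unital, apply Theorem~\ref{A}(a) to its invariant. Then $C^*(H\times J)=C^*(H)\otimes\cZ$ is classifiable and has the same invariant as $A$, so the two are isomorphic.

Let $A$ be non-unital. If some $u\in K_0(A)$ is strictly positive on all non-zero traces, let $T$ be the base of the cone on which $u$ takes the value $1$. Otherwise let $T$ be any compact base. Theorem~\ref{A} and classification give a model $H$ with
$$A\otimes\mathcal K\cong B:=C^*(H\times J\times R_\NN).$$
So $A$ is a non-unital hereditary subalgebra of $B$. The algebra $B$ has stable rank one \cite{Ro,FLL}. Hence Cuntz equivalent positive elements generate isomorphic hereditary subalgebras \cite{CEI}, and a strictly positive element of a non-unital hereditary subalgebra is not Cuntz equivalent to a projection. By \cite{ERS}, the Cuntz class of such an element is determined by its rank, which is a lower semicontinuous affine function $f\colon T\to(0,\infty]$. It thus suffices to find a non-compact open set $U\subseteq H^0\times X\times\NN$ whose measure for each $\nu\in T$ is $f(\nu)$. The reduction to $U$ is then a model for $A$.

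We view $T$ as the set of invariant probability measures on $H^0$. For $g\in C_c(H^0)_+$ put $\hat g(\nu)=\int g\,d\nu$. These functions are dense in $\Aff(T)_+$. Indeed, every bounded functional on $\Aff(T)$ has the form $a\nu_1-b\nu_2$ with $a,b\ge0$ and $\nu_i\in T$. If it is non-negative on all $\hat g$, then it is a finite positive invariant measure, and so it is non-negative on $\Aff(T)_+$. Density follows from the Hahn--Banach theorem.

Write $f$ as the supremum of a strictly increasing sequence $0=f_0<f_1<\cdots$ in $\Aff(T)$. Choose $g_n\in C_c(H^0)_+$ inductively with $f_{n-1}<\sum_{i\le n}\hat g_i<f_n$. Splitting each $g_n$ into finitely many equal parts, we obtain $f=\sum_n\hat g_n$ with $0\le g_n\le1$ and $g_n\ne0$.

There is a continuous $\phi\colon X\to[0,1]$ which pushes $\mu$ forward to Lebesgue measure. To see this, take a dense sequence $(b_n)$ in the unit ball of $C(X,\mathbb R)$ and independent uniform random variables $a_n\in[0,1]$. The function $\sum_n2^{-n}a_nb_n$ almost surely separates any two given points. By Fubini's theorem its distribution under $\mu$ almost surely has no atoms, and we compose it with its distribution function. Now
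$$U=\{(z,x,n)\mid\phi(x)<g_n(z)\}$$
is open and non-compact, and its measure for $\nu$ is $\sum_n\hat g_n(\nu)=f(\nu)$.
\end{proof}

The remaining case only needs Lemma~\ref{lem:skew}.

\begin{thm}\label{thm:pi}
Every purely infinite classifiable $\mathrm C^*$-algebra $A$ is the $\mathrm C^*$-algebra of a model.
\end{thm}

\begin{proof}
If $A$ is non-unital, it is the stabilisation of a unital corner, and we can multiply a model for the corner by $R_\NN$. So let $A$ be unital. By \cite{Ka}, $A$ is the $\mathrm C^*$-algebra of a second-countable topological graph. By \cite{Y,KL}, it follows that $A\cong C^*(G)$ for the Deaconu--Renault groupoid $G$ of a partially defined local homeomorphism. This groupoid is minimal, its unit space is compact, and its canonical cocycle $G\to\ZZ$ is injective on isotropy groups.

If $G$ is principal we are done. Otherwise $G^\zeta\times J$ is a model by Lemma~\ref{lem:skew}, and $A$ embeds unitally into $C^*(G^\zeta)\otimes\cZ$ by a map that is an isomorphism in $K$-theory. The latter algebra is classifiable and has no traces, so it is purely infinite \cite{Ro}. It is isomorphic to $A$ by the Kirchberg--Phillips theorem \cite{Ph}.
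\end{proof}

Theorems~\ref{thm:sf} and~\ref{thm:pi} prove Theorem~\ref{B}, and hence Corollary~\ref{C}.

\begin{ex}
There are unital classifiable algebras with a unique trace, $K_1=0$, and the following $K_0$-groups.
\begin{enumerate}
\item $M_0=\ZZ\oplus\ZZ/3$ with unit $(3,1)$. The torsion subgroup is a direct summand, but no complement contains the unit. This algebra is stably isomorphic to one with unit $(1,0)$, and the difference is made by the single piece $Z_0$.
\item $M_0\subseteq\prod_p\ZZ/p$, the product being over all primes, is the preimage of the rational line spanned by the unit $(1,1,\dots)$ in $\prod_p\ZZ/p\big/\bigoplus_p\ZZ/p$. The extension $0\to\bigoplus_p\ZZ/p\to M_0\to\mathbb Q\to0$ does not split, since the product has no non-zero divisible subgroup. Here infinitely many of the maps $f_m$ must be non-zero.
\end{enumerate}
By Theorem~\ref{B}, both algebras come from untwisted principal groupoids.
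\end{ex}

Our construction uses infinitely many copies of $J$, so it gives no bound on the dimension of the unit space. This is why we obtain $\cZ$-stability from a tensor factor and not from the nuclear dimension estimate of \cite{BL}. We leave open whether this can be improved:

\begin{quest}
Does every classifiable $\mathrm C^*$-algebra have an untwisted model with finite-dimensional unit space and finite dynamic asymptotic dimension?
\end{quest}

\end{document}
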